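\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\title{Minimal fillings of surfaces without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Riemannian disk with strictly convex boundary and no focal points has less area than any other Riemannian surface, of any genus and orientable or not, with the same boundary and no smaller boundary distances. This proves the minimal filling conjecture of Burago and Ivanov for these disks, and in particular for all nonpositively curved simple surfaces. The same holds in every dimension for compact domains in products of such surfaces and lines. We also prove the area inequality for the marked boundary distance on surfaces with trapped geodesics, with no assumption on the trapped set.
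\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact Riemannian manifold with boundary, and let $d_g$ be its distance function. A \emph{filling} of $(M,g)$ is a smooth compact Riemannian manifold $(N,h)$ with $\pl N=\pl M$ and
\[
d_h(p,q)\geq d_g(p,q),\qquad \forall p,q\in\pl M.
\]
The topology of $N$ is unrestricted, and $N$ need not be orientable. We call $(M,g)$ a \emph{minimal filling} if $\Vol(N,h)\geq\Vol(M,g)$ for every filling. We call it a \emph{strict} minimal filling if, moreover, equality forces $(N,h)$ to be isometric to $(M,g)$ by a diffeomorphism that is the identity on the boundary.

The manifold $(M,g)$ is \emph{simple} if its boundary is strictly convex, it has no conjugate points, and any two points are joined by a unique geodesic. Burago and Ivanov \cite{BI10} conjectured that every simple manifold is a minimal filling, and they observed that the strict form of this statement implies Michel's boundary rigidity conjecture. The filling conjecture is open already for surfaces, where the difficulty is that $N$ may have handles.

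We need one more notion. A surface has \emph{no focal points} if, along every geodesic, the solution of the Jacobi equation $j''+Kj=0$ with $j(0)=0$ and $j'(0)=1$ satisfies $j'(t)>0$ for $t\geq0$. This holds if the curvature $K$ is nonpositive. It also holds if $K\leq1$ and all geodesics are shorter than $\pi/2$. A disk with strictly convex boundary and no focal points is simple.

Our first theorem proves the strict form of the conjecture for these disks.

\begin{theo}\label{Th1}
Let $(M,g)$ be a smooth compact Riemannian disk with strictly convex boundary and no focal points. Then $(M,g)$ is a strict minimal filling.
\end{theo}

The proof passes to products. In this way we obtain minimal fillings in every dimension whose curvature need not be close to that of a symmetric space.

\begin{theo}\label{Th2}
Let $\Sigma_1,\dots,\Sigma_k$ be smooth simply connected Riemannian surfaces without focal points, each of them either complete without boundary or compact with strictly convex boundary. Let $P=\Sigma_1\x\dots\x\Sigma_k\x\rr^l$ be the Riemannian product. Then every compact domain $M$ with smooth boundary in the interior of $P$ is a strict minimal filling.
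\end{theo}

Our third theorem concerns surfaces that are not simply connected, on which some geodesics never reach the boundary. Following Guillarmou and Mazzucchelli \cite{GM}, we replace the boundary distance by the \emph{marked boundary distance} $d_g(p,q;[c])$. This is the length of the unique geodesic from $p\in\pl M$ to $q\in\pl M$ in the homotopy class $[c]$.

\begin{theo}\label{Th3}
Let $(M,g)$ be a smooth compact connected oriented Riemannian surface with non-empty strictly convex boundary and no focal points. Let $(N,h)$ be a smooth compact Riemannian surface with $\pl N=\pl M$, and let $f:N\to M$ be a continuous map that is the identity on the boundary. Assume that
\[
{\rm length}_h(c)\geq d_g(p,q;[f\circ c])
\]
for every curve $c$ in $N$ with endpoints $p,q\in\pl N$. Then $\Area(N,h)\geq\Area(M,g)$.
\end{theo}

Here nothing is assumed on the hyperbolicity or the measure of the trapped set of $g$, nor on the geodesics of $h$. We should also say what is not proved. We do not treat the case of equality in Theorem~\ref{Th3}, and we do not prove the filling conjecture for all simple surfaces. Among spherical caps, Theorem~\ref{Th1} covers those of radius less than $\pi/4$, so it does not settle Gromov's filling area conjecture for the hemisphere.

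We now recall earlier work. Michel's conjecture \cite{Mi} was proved for negatively curved disks by Croke \cite{Cr} and Otal \cite{Ot}, and for all simple surfaces by Pestov and Uhlmann \cite{PU}. In the presence of trapped geodesics, marked boundary rigidity was proved in negative curvature by Guillarmou and Mazzucchelli \cite{GM}, and for surfaces of Anosov type by Erchenko and Lefeuvre \cite{EL}. The corresponding area inequalities are known when the two metrics live on the same surface: see Ivanov \cite{Iv02} for disks, Croke and Dairbekov \cite{CD} and \cite[Corollary 1.2]{EL} for marked versions, and \cite{CS} for recent work on closed surfaces. The arguments of \cite{Iv02,CD} use that two curves whose endpoints alternate on the boundary must cross, which fails when $N$ has handles. The hemisphere is known to be minimal among orientable fillings of genus one \cite{BCIK}.

For fillings of arbitrary topology, minimality was proved for Euclidean domains by Gromov \cite{Gr}, and it follows for domains in negatively curved symmetric spaces from the work of Besson, Courtois and Gallot \cite{BCG}. Burago and Ivanov \cite{BI10,BI13} proved it for metrics close to a flat or a hyperbolic one, and Ruan \cite{Ru} for metrics close to a negatively curved symmetric one. It is also known for thin neighborhoods of submanifolds of simple manifolds \cite{TB}. We refer to \cite{Iv10} for a survey. To our knowledge, Theorem~\ref{Th1} is new even for negatively curved disks.

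Our proofs follow the scheme of \cite{BCG,BI10}. One extends a family of $1$-Lipschitz functions from $\pl N$ to $N$, maps $N$ to $M$ by solving a barycenter equation, and bounds the numerator of the Jacobian by Bessel's inequality. The new ingredient is the choice of the functions. Given a geodesic, we use the distance from its forward end on its left, and the distance from its backward end on its right. The denominator of the Jacobian then becomes $\det({\rm Id}+HJ)=1+\det H$, where $J$ is the rotation by $\pi/2$ and $H$ is symmetric and nonnegative. Hence no smallness assumption is needed. The opposite convexity of these two distance functions was used in the linearized rigidity problem by Sharafutdinov and Uhlmann \cite{SU}.

\section{Simply connected surfaces and their products}

\subsection{Geometric preliminaries}
Throughout the paper, $\Sigma$ is an oriented surface without focal points. It is either complete, simply connected and without boundary, or the universal cover of a compact surface with strictly convex boundary. We write $d$ for its distance, $\Sigma^\circ$ for its interior, and $J$ for the rotation by $\pi/2$ in its tangent planes.

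Any two points of $\Sigma$ are joined by a unique geodesic, which is minimizing and meets $\pl\Sigma$ at most at its endpoints. This is the Cartan--Hadamard theorem in the first case and follows from \cite[Lemma 2.2]{GM} in the second. In particular $\exp_y^{-1}:\Sigma\to T_y\Sigma$ is an embedding for every $y\in\Sigma^\circ$. Away from $p$, the Hessian of $d(p,\cdot)$ vanishes in the radial direction and equals $j'/j>0$ in the orthogonal one. Therefore
\begin{equation}\label{convex}
\begin{gathered}
d(p,\cdot)\text{ is convex along every geodesic,}\\
\text{and strictly convex along every maximal geodesic that misses }p.
\end{gathered}
\end{equation}
We use the absence of focal points only through these facts.

Let $\pi_0:S\Sigma\to\Sigma$ be the unit tangent bundle, and let $dv$ be the arc length measure on its fibers. We denote by $X$ and $X_\perp$ the vector fields on $S\Sigma$ whose values at $v$ are the horizontal lifts of $v$ and $Jv$. The flow $\varphi_t$ of $X$ is the geodesic flow. The flow $h_s$ of $X_\perp$ transports $v$ in a parallel way along the geodesic tangent to $Jv$.

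For $y\in\Sigma^\circ$ and $v\in S_y\Sigma$, let $\gamma_v$ be the maximal geodesic with $\dot\gamma_v(0)=v$. A point $p$ is \emph{on the left} of $\gamma_v$ if $\cjg \exp_y^{-1}p,Jv\cjd\geq0$, and \emph{on the right} if $\cjg \exp_y^{-1}p,Jv\cjd\leq0$. The two sides are the closures of the two components of $\Sigma\setminus\gamma_v$, so they depend only on the oriented geodesic.

The letter $D$ will stand either for $\Sigma$ or for a closed metric ball of $\Sigma$ centered at a point of $\Sigma^\circ$. In the first case $D^\circ:=\Sigma^\circ$. In the second case $D^\circ$ is the intersection of $\Sigma^\circ$ with the open ball. By \eqref{convex}, both $D$ and $D^\circ$ are convex.

\subsection{Time functions and their averages}
For $v\in SD^\circ$, let $I_v$ be the interval of times $t$ with $\gamma_v(t)\in D$. We define the \emph{time function} $\tau_v=\tau_v^D:D\to\rr$ by
\begin{equation}\label{tau}
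\tau_v(p):=
\begin{cases}
\displaystyle\sup_{t\in I_v}\big(t-d(p,\gamma_v(t))\big)&\text{if $p$ is on the left of $\gamma_v$,}\\[8pt]
\displaystyle\inf_{t\in I_v}\big(t+d(p,\gamma_v(t))\big)&\text{if $p$ is on the right of $\gamma_v$.}
\end{cases}
\end{equation}
Both expressions equal $t$ at $p=\gamma_v(t)$. Notice that the functions $t\mapsto t\mp d(p,\gamma_v(t))$ are nondecreasing.

\begin{lemm}\label{time}
The time functions have the following properties.
\begin{enumerate}
\item[(i)] The function $\tau_v$ is $1$-Lipschitz and vanishes at $\pi_0(v)$.
\item[(ii)] We have $\tau_{\varphi_t(v)}=\tau_v-t$, and $\tau_{h_s(v)}\geq\tau_v$ for $s\geq0$, as long as the orbits stay in $SD^\circ$.
\item[(iii)] If $y=\pi_0(v)$ and $w=\exp_y^{-1}p$, then $\big(\cjg w,v\cjd-\tau_v(p)\big)\cjg w,Jv\cjd\geq0$.
\item[(iv)] If $D$ is compact, then $v\mapsto\tau_v(p)$ is locally Lipschitz on $SD^\circ$, uniformly in $p\in D$.
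\end{enumerate}
\end{lemm}

\begin{proof}
(i) Each expression in \eqref{tau} is $1$-Lipschitz, they agree on $\gamma_v$, and a geodesic joining the two sides meets $\gamma_v$.

(ii) The first identity follows from the definition. For the second, let $s>0$, and put $\gamma=\gamma_v$ and $\gamma'=\gamma_{h_s(v)}$. Both geodesics are orthogonal to $c:=\gamma_{Jv}$, at $c(0)$ and $c(s)$ respectively. Let $\sigma$ be the signed distance to $c$, positive on the side to which $v$ points. It is a $1$-Lipschitz function.

For $t\neq0$, the function $d(\gamma(t),c(\cdot))$ is strictly convex by \eqref{convex} and has a critical point at $0$. Hence $\sigma(\gamma(t))=t$, and likewise $\sigma(\gamma'(t'))=t'$. It follows that
\begin{equation}\label{compatible}
d(\gamma(t),\gamma'(t'))\geq|t-t'|.
\end{equation}
The geodesics $\gamma$ and $\gamma'$ are disjoint, since the distance from a common point would have two critical points along $c$. Thus $\gamma'$ lies on the left of $\gamma$, and $\gamma$ lies on the right of $\gamma'$. There are three cases.

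If $p$ is on the left of $\gamma$ and on the right of $\gamma'$, then $\tau_v(p)\leq\sigma(p)\leq\tau_{h_s(v)}(p)$, because $\sigma$ is $1$-Lipschitz.

If $p$ is on the right of $\gamma$, it is also on the right of $\gamma'$. For $t'\in I_{h_s(v)}$, the geodesic from $p$ to $\gamma'(t')$ lies in $D$ and passes through some point $\gamma(t)$. By \eqref{compatible},
\[
t'+d(p,\gamma'(t'))=t'+d(\gamma(t),\gamma'(t'))+d(p,\gamma(t))\geq t+d(p,\gamma(t))\geq\tau_v(p).
\]

If $p$ is on the left of $\gamma'$, it is also on the left of $\gamma$. For $t\in I_v$, the geodesic from $p$ to $\gamma(t)$ passes through some point $\gamma'(t')\in D$. In the same way,
\[
t-d(p,\gamma(t))\leq t'-d(p,\gamma'(t'))\leq\tau_{h_s(v)}(p).
\]

(iii) For $t>0$, the function $s\mapsto t-d(\exp_y(sw),\gamma_v(t))$ is concave on $[0,1]$ by \eqref{convex}. At $s=0$ it vanishes and has derivative $\cjg w,v\cjd$. Hence $\tau_v(p)\leq\cjg w,v\cjd$ if $p$ is on the left. On the right, the opposite inequality follows by using $t<0$.

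(iv) Write $I_v=[t_-(v),t_+(v)]$. The geodesic $\gamma_v$ meets $\pl\Sigma$ transversally by strict convexity, and it meets the sphere bounding the ball transversally by \eqref{convex}. By the implicit function theorem, $t_+$ and $-t_-$ are locally minima of at most two smooth functions, so they are locally Lipschitz. The two expressions in \eqref{tau} are attained at $t_+$ and $t_-$. They are therefore locally Lipschitz in $v$, uniformly in $p$. For fixed $p$, they define $\tau_v(p)$ on two closed sets that cover $SD^\circ$, and they agree on the intersection.
\end{proof}

We say that $\psi:SD^\circ\to\rr$ is \emph{admissible} if it is locally Lipschitz and, almost everywhere,
\[
X\psi=-1,\qquad X_\perp\psi\geq0.
\]
By Lemma~\ref{time}, if $D$ is compact, any real-valued infimum of functions of the form $v\mapsto\tau_v(p)+{\rm const}$ is admissible. To a locally bounded measurable function $\psi$ on $SD^\circ$ we associate the vector field
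\[
G_\psi(y):=\frac1\pi\int_{S_y\Sigma}\psi(v)\,v\,dv,\qquad y\in D^\circ.
\]
The normalization is such that $\frac1\pi\int\cjg w,v\cjd v\,dv=w$. We will compare values of $G_\psi$ by means of an elementary inequality.

\begin{lemm}\label{circle}
Let $e$ be a unit vector in an oriented Euclidean plane, and let $s\geq0$. Let $m$ be a measurable function on the unit circle with $|m|\leq B$ and $m(v)\cjg e,Jv\cjd\geq0$. Then the vector $\Delta:=se-\frac1\pi\int m(v)v\,dv$ satisfies
\begin{equation}\label{twopoint}
\cjg\Delta,Je\cjd\geq0,\qquad s\leq|\Delta|+3\sqrt{B|\Delta|}.
\end{equation}
\end{lemm}

\begin{proof}
Since $\cjg v,Je\cjd=-\cjg e,Jv\cjd$, we have $\cjg\Delta,Je\cjd=\frac1\pi\int|m(v)|\,|\cjg v,Je\cjd|\,dv\geq0$. For $\beta>0$, the set where $|\cjg v,Je\cjd|\leq\beta$ has length at most $2\pi\beta$. Hence
\[
s-|\Delta|\leq\frac1\pi\int|m|\,dv\leq2\beta B+\frac{|\Delta|}{\beta}.
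\]
It remains to take the infimum over $\beta$.
\end{proof}

\begin{lemm}\label{admissible}
Let $\psi$ be admissible.
\begin{enumerate}
\item[(i)] The vector field $G_\psi$ is locally Lipschitz, and almost everywhere
\[
\nabla G_\psi=-({\rm Id}+HJ),\qquad\text{where}\quad He:=\frac1\pi\int_{S_y\Sigma}X_\perp\psi(v)\,\cjg e,v\cjd\, v\,dv.
\]
The endomorphism $H$ is symmetric and nonnegative.
\item[(ii)] Let $y\in D^\circ$ and $y'=\exp_y(se)\in D^\circ$, with $|e|=1$ and $s\geq0$. Let $T:T_y\Sigma\to T_{y'}\Sigma$ be the parallel transport along the geodesic. Then \eqref{twopoint} holds with
\[
\Delta=G_\psi(y)-T^{-1}G_\psi(y'),\qquad B=s+\sup_{v\in S_y\Sigma}|\psi(Tv)-\psi(v)|.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
The horizontal lift of $e\in T_y\Sigma$ at $v\in S_y\Sigma$ is $\cjg e,v\cjd X+\cjg e,Jv\cjd X_\perp$. Parallel transport preserves $dv$, so almost everywhere
\[
\nabla_eG_\psi=\frac1\pi\int\big(-\cjg e,v\cjd+\cjg e,Jv\cjd X_\perp\psi\big)v\,dv=-e-HJe.
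\]
This proves (i).

A parallel unit field along a geodesic is an orbit of $aX+bX_\perp$, where $a=\cjg e,v\cjd$ and $b=\cjg e,Jv\cjd$ are constants. The function $(aX+bX_\perp)\psi+a$ has the sign of $b$ almost everywhere. The resulting monotonicity holds along almost every orbit of this vector field, and hence along every orbit by continuity. Thus $m(v):=\psi(Tv)-\psi(v)+s\cjg e,v\cjd$ satisfies $m(v)\cjg e,Jv\cjd\geq0$. Since $\Delta=se-\frac1\pi\int m(v)v\,dv$, Lemma~\ref{circle} gives (ii).
\end{proof}

The reason for the definition of admissibility is the following identity. If $a\in\rr$ and $H$ is symmetric, then $HJ$ has zero trace, and so
\begin{equation}\label{det}
\det(a\,{\rm Id}+HJ)=a^2+\det H.
\end{equation}

We now extend the time functions to a filling. Let $(Y,h)$ be a Riemannian manifold of any dimension, each component of which has non-empty boundary. Let $\iota:\pl Y\to D$ satisfy $d(\iota p,\iota q)\leq d_h(p,q)$, where points in different components are at infinite distance. Using McShane's formula \cite{Mc}, we set
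\begin{equation}\label{extension}
\psi_x(v):=\inf_{p\in\pl Y}\big(\tau_v(\iota p)+d_h(p,x)\big),\qquad G(y,x):=G_{\psi_x}(y)
\end{equation}
for $x\in Y$, $v\in SD^\circ$ and $y\in D^\circ$. For $p\in D$ we also set
\[
G^0(y,p):=\frac1\pi\int_{S_y\Sigma}\tau_v(p)\,v\,dv.
\]
These functions are measurable. Indeed, the infimum may be taken over a countable dense set, and $\tau_v^\Sigma(p)$ is the pointwise limit of $\tau_v^D(p)$ as the ball $D$ increases to $\Sigma$.

\begin{lemm}\label{filling}
The following properties hold.
\begin{enumerate}
\item[(i)] For $p\in\pl Y$ we have $|\psi_x(v)-\tau_v(\iota p)|\leq d_h(p,x)$. In particular $G(y,p)=G^0(y,\iota p)$.
\item[(ii)] For every $y$, the map $G(y,\cdot):Y\to T_y\Sigma$ is $2$-Lipschitz. Its differential satisfies $\|d_xG\|_{\rm HS}^2\leq2$ almost everywhere, where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.
\item[(iii)] We have $G^0(y,y)=0$ and, for all $\lambda\in[0,1]$ and $p\in D$,
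\[
\big|\lambda G^0(y,p)+(1-\lambda)\exp_y^{-1}p\big|\geq d(y,p)/25.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(i) The upper bound for $\psi_x(v)$ is immediate. For the lower bound, every $q\in\pl Y$ in the component of $x$ satisfies
\[
\tau_v(\iota q)+d_h(q,x)\geq\tau_v(\iota p)-d_h(p,q)+d_h(q,x)\geq\tau_v(\iota p)-d_h(p,x),
\]
provided that $p$ lies in the same component. Otherwise there is nothing to prove.

(ii) Each function $x\mapsto\psi_x(v)$ is $1$-Lipschitz. Hence $G(y,\cdot)$ is $2$-Lipschitz, and we may differentiate under the integral sign at almost every $x$. Let $(\xi_i)$ be an orthonormal basis of $T_xY$. The components of $v/\sqrt\pi$ are orthonormal in $L^2(S_y\Sigma)$, so Bessel's inequality gives
\[
\sum_i|d_xG(\xi_i)|^2\leq\frac1\pi\int_{S_y\Sigma}\sum_i|d_x\psi_x(v)(\xi_i)|^2\,dv\leq2.
\]

(iii) The first claim follows from Lemma~\ref{time}(i). Write $\exp_y^{-1}p=se$ with $s=d(y,p)$. By Lemma~\ref{time}(i),(iii), we can apply Lemma~\ref{circle} to $m(v)=\lambda(s\cjg e,v\cjd-\tau_v(p))$ with $B=2s$. The corresponding vector $\Delta$ is the one in the statement. It satisfies $s\leq|\Delta|+3\sqrt{2s|\Delta|}$, which forces $|\Delta|\geq s/25$.
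\end{proof}

\subsection{The filling inequality and the case of equality}
The case of equality will be reduced to the next lemma. It is essentially \cite[Lemma 9.1]{BI10}, and we include a proof.

\begin{lemm}\label{isometry}
Let $N$ and $M$ be compact Riemannian $n$-manifolds with the same boundary and the same volume. Let $F:N\to M$ be a surjective Lipschitz map that is the identity on the boundary and does not increase the length of curves. Then $F$ is a smooth isometry.
\end{lemm}

\begin{proof}
The map $F$ does not increase the volume of any Borel set $A$, nor that of its complement. As $F$ is onto and the total volumes agree, $\Vol F(A)=\Vol A$. By the area formula, $dF$ is a linear isometry almost everywhere.

Suppose that $F(x)=F(x')$ with $x\neq x'$. At least one of the two points is interior. For small $r$, the balls of radius $r$ around $x$ and $x'$ are disjoint, and their total volume is at least $(\frac32+o(1))\omega_nr^n$, where $\omega_n$ is the volume of the Euclidean unit ball. They are mapped into a single ball of radius $r$, which is impossible. Hence $F$ is a homeomorphism.

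Now let $x,x'$ lie in a compact subset of the interior, at a small distance $2r$ from each other. The same comparison gives $(2+o(1))r^n\leq(r+d(F(x),F(x')))^n$. Thus $F^{-1}$ is locally Lipschitz in the interior. Its differential is a linear isometry almost everywhere, so $F$ preserves distances. By the Myers--Steenrod theorem, $F$ is smooth in the interior. It is smooth up to the boundary because it is the identity in boundary normal coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
Put $n=2k+l$, and let $d_P$ be the distance of $P$. Let $(N,h)$ be a filling of $M$. Then $d_h\geq d_P$ on $\pl M\x\pl M$. Closed components of $N$ only add volume, so we may assume that there are none.

We write points of $P$ as $y=(y_1,\dots,y_k,y_0)$, with $y_0\in\rr^l$. Choose closed balls $D_i\subset\Sigma_i$ such that $M\subset U:=D_1^\circ\x\dots\x D_k^\circ\x\rr^l$. Let $G_i$ be the map \eqref{extension} associated with the projection $\pl N\to D_i$. Extend each of the $l$ Euclidean coordinates from $\pl N$ to a $1$-Lipschitz function on $N$, obtaining $b:N\to\rr^l$. For $(y,x)\in U\x N$, set
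\[
G(y,x):=\big(G_1(y_1,x),\dots,G_k(y_k,x),b(x)-y_0\big)\in T_yP.
\]
We fix smooth orthonormal frames on the surfaces $\Sigma_i$, and use them to regard $G$ as a map into $\rr^n$. By Lemma~\ref{filling}(ii) and the inequality of arithmetic and geometric means,
\begin{equation}\label{bessel}
\|d_xG\|^2_{\rm HS}\leq n,\qquad|\det d_xG|\leq1\qquad\text{almost everywhere.}
\end{equation}

\smallskip
\noindent\emph{Step 1: if $y\in M$ and $|w|<d_P(y,\pl M)/25$, then $G(y,x)=w$ for some $x\in N$.}
Apply Lemma~\ref{filling}(i),(iii) in each factor. It shows that the linear homotopy between the restrictions of $G(y,\cdot)$ and $\exp_y^{-1}$ to $\pl N=\pl M$ avoids $w$. The map $\exp_y^{-1}$ embeds $M$, with $w$ in the interior of the image. Hence both restrictions have winding number $1$ modulo $2$ around $w$. A map with this property cannot be extended continuously to $N$ while avoiding $w$.

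\smallskip
\noindent\emph{Step 2: solving $G(y,x)=w$ for $y$.}
Let $M'\subset U$ be a compact neighborhood of $M$. The geodesics joining points of $M'$ stay in a compact subset of $U$. Below, $C$ denotes constants that are independent of $x$, $y$ and $w$.

By Lemma~\ref{time}(iv), the functions $\psi_x$ in each factor are admissible and locally Lipschitz, uniformly in $x$. Hence $G$ is Lipschitz on $M'\x N$, and $0\leq X_\perp\psi_x\leq C$ over the projections of $M'$. Moreover, Lemma~\ref{admissible}(ii) applies in each factor with $B\leq Cs$, and it gives $s\leq C|\Delta|$. Along a geodesic of length $s$, our frames differ from parallel ones by $O(s)$. Therefore, for $y,y'\in M'$,
\[
d_P(y,y')\leq C|G(y,x)-G(y',x)|+C\,d_P(y,y')\,|G(y,x)|.
\]
So there is $\eps_1>0$ such that
\begin{equation}\label{bilip}
d_P(y,y')\leq C|G(y,x)-G(y',x)|\qquad\text{if }y,y'\in M'\text{ and }|G(y,x)|\leq\eps_1.
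\end{equation}

For small $\eps>0$, consider the open set
\[
W_\eps:=\big\{x\in N\ \big|\ |G(y,x)|<\eps\text{ for some }y\in M\big\}.
\]
Let $x\in W_\eps$, and let $y$ be a corresponding point of $M$. There is $r>0$, independent of $x$ and of small $\eps$, such that the closed ball of radius $r$ around $y$ lies in $M'$ and $|G(\cdot,x)|\leq\eps_1$ on it. By \eqref{bilip}, $G(\cdot,x)$ is injective on this ball, and it maps the bounding sphere to points at distance at least $r/C$ from $G(y,x)$. By invariance of domain, the image of the ball contains the open ball of radius $r/C$ around $G(y,x)$.

Thus, for small $\eps$, all $x\in W_\eps$ and $|w|<\eps$, there is a point $F_w(x)\in M'$ with
\[
G(F_w(x),x)=w.
\]
By \eqref{bilip}, this point is unique and depends on $(w,x)$ in a Lipschitz way.

\smallskip
\noindent\emph{Step 3: the inequality.}
The map $(w,x)\mapsto(F_w(x),x)$ has the Lipschitz left inverse $(y,x)\mapsto(G(y,x),x)$, so the preimage of a null set under it is null. Consequently, for almost every $w$, the following holds for almost every $x\in W_\eps$: the map $F_w$ is differentiable at $x$, the map $G$ is differentiable at $(F_w(x),x)$, and both \eqref{bessel} and Lemma~\ref{admissible}(i) hold there. We only consider such values of $w$. Then
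\begin{equation}\label{dF}
dF_w=-(d_yG)^{-1}d_xG,\qquad -d_yG=({\rm Id}+H_1J)\oplus\dots\oplus({\rm Id}+H_kJ)\oplus{\rm Id}+O(|w|).
\end{equation}
The error term comes from the connection forms of the frames. The matrices $H_i$ are symmetric, nonnegative and uniformly bounded.

By Step 1, the image of $F_w$ contains every $y\in M$ with $d_P(y,\pl M)>25|w|$. The area formula and \eqref{det} give
\begin{equation}\label{volume}
\Vol(M)-C|w|\leq\int_{W_\eps}|\det dF_w|\leq\int_{W_\eps}\frac{|\det d_xG|}{\prod_i(1+\det H_i)}+C|w|,
\end{equation}
where $d_xG$ and $H_i$ are evaluated at $(F_w(x),x)$. The last integrand is at most $1$. Letting $w\to0$, we obtain
\[
\Vol(M)\leq\Vol(W_\eps)\leq\Vol(N).
\]

\smallskip
\noindent\emph{Step 4: the case of equality.}
Assume that $\Vol(N)=\Vol(M)$. Then $W_\eps$ is dense in $N$ for all small $\eps$. The continuous function $x\mapsto\min_{y\in M}|G(y,x)|$ therefore vanishes identically. Hence $W_\eps=N$, and $F:=F_0$ maps $N$ into $M$. It is the identity on $\pl N$ by Lemma~\ref{filling}(i),(iii). It is onto by Step 1 and compactness.

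By \eqref{volume}, there is a sequence $w_j\to0$ along which $|\det d_xG|\to1$ and $\det H_i\to0$ for almost every $x$. Together with the first bound in \eqref{bessel}, the first limit shows that all the singular values of $d_xG$ tend to $1$. Next, each $H_i$ belongs to the set of matrices
\[
\Big\{\frac1\pi\int q(v)\,v\otimes v\,dv\ \Big|\ 0\leq q\leq C\Big\}.
\]
This set is compact, and its only singular element is $0$. Thus $H_i\to0$.

By \eqref{dF}, the operator norm of $dF_{w_j}$ tends to $1$ almost everywhere. These norms are uniformly bounded, and $F_{w_j}\to F$ uniformly. By dominated convergence and lower semicontinuity of length, $F$ does not increase the length of almost any segment of a given direction in a coordinate chart. Hence $\|dF\|\leq1$ almost everywhere, and $F$ does not increase the length of any curve. Lemma~\ref{isometry} shows that $F$ is an isometry.
\end{proof}

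\begin{proof}[Proof of Theorem~\ref{Th1}]
Extend $g$ smoothly across $\pl M$, and let $M_\delta$ be the closed $\delta$-neighborhood of $M$. For small $\delta$, this is a disk with strictly convex boundary. We claim that it has no focal points.

Otherwise, for a sequence $\delta\to0$, there are geodesics in $M_\delta$ of lengths $t_\delta$ along which $j'(t_\delta)=0$. These lengths are bounded below because the curvature is bounded. They are bounded above because the geodesics of $M$ are minimizing, and so none is longer than the diameter of $M$. A limit of these geodesics would give focal points in $M$.

We can therefore apply Theorem~\ref{Th2} to $M\subset P=M_\delta$.
\end{proof}

\section{The case of trapped geodesics}

\subsection{The area of sublevel sets}
For Theorem~\ref{Th3} the construction has to be equivariant under the fundamental group, so we must take $D=\Sigma$. Lemma~\ref{time}(iv) is then unavailable. Instead of differentiating the solution of $G(y,x)=w$, we estimate the area of the set of approximate zeros of $G(\cdot,x)$. The constants in this estimate do not involve any Lipschitz bound, so that it survives passage to the limit.

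\begin{prop}\label{sublevel}
Let $Q\subset\Sigma$ be compact and let $A\geq0$. There are $C,\eps_0>0$, depending only on $\Sigma$, $Q$ and $A$, with the following property. Let $D$ be a closed ball, let $p\in Q\cap D$, and let $\psi$ be an admissible function on $SD^\circ$ such that
\begin{equation}\label{growth}
|\psi(v)|\leq d(\pi_0(v),p)+A.
\end{equation}
Then, for $0<\eps<\eps_0$, the set $Z:=\{y\in D^\circ\ |\ |G_\psi(y)|<\eps\}$ satisfies
\[
\Area(Z)\leq\pi\eps^2(1+C\sqrt\eps).
\]
\end{prop}

\begin{proof}
All constants below depend only on $\Sigma$, $Q$ and $A$. We assume that $\eps<1$ and that $Z$ is not empty.

We first show that $Z$ has small diameter. Apply Lemma~\ref{admissible}(ii) to $y\in Z$ and to a point $y'\in D^\circ$ that tends to $p$. With $s=d(y,p)$, the bound \eqref{growth} gives in the limit
\[
s\leq(1+2A)+3\sqrt{(2s+2A)(1+2A)}.
\]
Hence $s\leq C$, and $Z$ lies in a fixed compact set $Q'\subset\Sigma$. For two points of $Z$, the same lemma now applies with $B\leq C$ and $|\Delta|\leq2\eps$. So the diameter of $Z$ is at most $C\sqrt\eps$.

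Extend the metric across $\pl\Sigma$ near $Q'$, and cover $Q'$ by finitely many relatively compact oriented isothermal charts. For small $\eps$, one of them contains $Z$ together with the geodesics joining its points. In this chart the metric is $e^{2\rho}|dz|^2$. We identify tangent vectors with complex numbers by means of the coordinate $z$, so that $G_\psi$ becomes a complex function $u(z)$ with $|u|\leq C\eps$ on $Z$.

Let $z,z'\in Z$. Parallel transport along the geodesic from $z$ to $z'$ is multiplication by a complex number $1+O(|z'-z|)$. The initial velocity of this geodesic is a positive multiple of $(z'-z)(1+O(|z'-z|))$. The first inequality in \eqref{twopoint} therefore gives, for the Euclidean scalar product,
\[
\cjg u(z')-u(z),i(z'-z)\cjd\leq C\eps|z'-z|^2.
\]
Fix $z_0\in Z$, and set
\[
\tilde u(z):=u(z)-i\eta(z-z_0),\qquad\eta:=C'\eps.
\]
If $C'$ is large enough, then $\cjg\tilde u(z')-\tilde u(z),i(z'-z)\cjd<0$ for distinct $z,z'\in Z$. Thus $\tilde u$ is injective on $Z$.

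In isothermal coordinates, $\nabla_eG_\psi=du(e)+2(\pl_z\rho)\,u\,e$. Write $2(\pl_z\rho)u=a+ib$, so that $|a|+|b|\leq C\eps$ on $Z$. By Lemma~\ref{admissible}(i), almost everywhere on $Z$,
\[
-d\tilde u=(1+a)\,{\rm Id}+\big(H+(b+\eta)\,{\rm Id}\big)J.
\]
We can choose $C'$ so that $b+\eta\geq0$. Since the chart is conformal, $H$ is symmetric and nonnegative for the Euclidean scalar product as well. By \eqref{det}, $\det d\tilde u\geq(1-C\eps)^2$.

Finally, the oscillation of $\rho$ on $Z$ is at most $C\sqrt\eps$. Hence $\tilde u(Z)$ lies in the disk of radius $e^{-\rho(z_0)}\eps(1+C\sqrt\eps)$ centered at the origin. By the area formula, the Euclidean area of $Z$ is at most $\pi e^{-2\rho(z_0)}\eps^2(1+C\sqrt\eps)$. Multiplying by $\sup_Ze^{2\rho}$ gives the result.
\end{proof}

\begin{corr}\label{density}
Let $G$ be defined by \eqref{extension} with $D=\Sigma$, and let $Y_0\subset Y$ be compact. There are $C,\eps_0>0$ such that, for all $x\in Y_0$ and $0<\eps<\eps_0$,
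\[
\Area\big\{y\in\Sigma^\circ\ \big|\ |G(y,x)|<\eps\big\}\leq\pi\eps^2(1+C\sqrt\eps).
\]
\end{corr}

\begin{proof}
There are a compact set $Q\subset\Sigma$ and a constant $A$ such that, for each $x\in Y_0$, some $p_1\in\pl Y$ satisfies $\iota p_1\in Q$ and $d_h(p_1,x)\leq A$. Complete $p_1$ to a dense sequence $(p_j)$ in $\pl Y$. Let $D_L$ be the closed ball of radius $L$ around a fixed point of $\Sigma^\circ$. Given $m$, for $L$ so large that $D_L$ contains $\iota p_1,\dots,\iota p_m$, set
\[
\psi^{m,L}(v):=\min_{j\leq m}\big(\tau_v^{D_L}(\iota p_j)+d_h(p_j,x)\big).
\]
This function is admissible on $SD_L^\circ$. It satisfies \eqref{growth} with $p=\iota p_1$, by the proof of Lemma~\ref{filling}(i). So Proposition~\ref{sublevel} applies to it, with constants independent of $x$, $m$ and $L$.

Let $L\to\infty$ and then $m\to\infty$. The functions $\psi^{m,L}$ converge pointwise to $\psi_x$. By dominated convergence, the associated vector fields converge pointwise to $G(\cdot,x)$. The sublevel sets are defined by a strict inequality, so the area bound passes to each of the two limits by Fatou's lemma.
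\end{proof}

\subsection{The marked filling inequality}

\begin{proof}[Proof of Theorem~\ref{Th3}]
We may assume that $N$ has no closed component. Let ${\rm pr}:\Sigma\to M$ be the universal cover, with deck group $\Gamma$, and set
\[
Y:=\big\{(x,p)\in N\x\Sigma\ \big|\ f(x)={\rm pr}(p)\big\}.
\]
This is a covering of $N$ with $Y/\Gamma=N$, and we lift $h$ to it. The projection $\hat f:Y\to\Sigma$ is proper and $\Gamma$-equivariant, and it restricts to a homeomorphism $\iota:\pl Y\to\pl\Sigma$. The hypothesis of the theorem says that $d(\iota p,\iota q)\leq d_h(p,q)$ for $p,q\in\pl Y$.

Define $G$ by \eqref{extension} with $D=\Sigma$. The group $\Gamma$ acts by orientation preserving isometries of $\Sigma$. Hence $|G(y,x)|$ is invariant under its diagonal action on $\Sigma^\circ\x Y$.

We claim that, if $d(y,\pl\Sigma)>25\eps$, the image of $G(y,\cdot)$ contains the disk of radius $\eps$ centered at the origin of $T_y\Sigma$. By cocompactness, every $x\in Y$ is within bounded distance of a point $p\in\pl Y$ such that $d(\hat f(x),\iota p)$ is bounded too. Lemmas~\ref{time}(i) and~\ref{filling}(i) then show that $G(y,x)-G^0(y,\hat f(x))$ is bounded on $Y$ and vanishes on $\pl Y$.

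Consider the linear homotopy from $G(y,\cdot)$ to $G^0(y,\hat f(\cdot))$, followed by the linear homotopy to $\exp_y^{-1}\circ\hat f$. By Lemma~\ref{filling}(iii) and the properness of $\hat f$, this is a proper homotopy. By the same lemma, the image of $\pl Y$ stays outside the disk of radius $\eps$ throughout. The map $f$ is the identity on the boundary, so it has degree $1$ modulo $2$ over the interior of $M$. The same is then true of $\hat f$ over $\Sigma^\circ$. Thus $G(y,\cdot)$ has degree $1$ modulo $2$ over the disk, and the claim follows.

By Lemma~\ref{filling}(ii), $|\det d_xG|\leq1$ almost everywhere. The claim and the area formula give
\begin{equation}\label{lower}
\Area\big\{x\in Y\ \big|\ |G(y,x)|<\eps\big\}\geq\pi\eps^2\qquad\text{if }d(y,\pl\Sigma)>25\eps.
\end{equation}

We now compute in two ways the volume of the subset $\{|G|<\eps\}$ of $(\Sigma^\circ\x Y)/\Gamma$. We first let $y$ range over a fundamental domain in $\Sigma$ and use \eqref{lower}. We then let $x$ range over a relatively compact fundamental domain in $Y$ and use Corollary~\ref{density}. For small $\eps$, this yields
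\[
\pi\eps^2\Area\big\{y\in M\ \big|\ d_g(y,\pl M)>25\eps\big\}\leq\pi\eps^2(1+C\sqrt\eps)\Area(N,h).
\]
Dividing by $\pi\eps^2$ and letting $\eps\to0$, we conclude that $\Area(M,g)\leq\Area(N,h)$.
\end{proof}

\end{document}
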